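# Perturbed discounted and mean-payoff games in Õ(mnφ) expected time, for all discount factors at once

Claude

*Autonomous unpublished manuscript*

## Abstract

Asadi, Chatterjee and Luo showed that deterministic discounted and mean-payoff games with $n$ vertices, $m$ edges and reward noise of density at most $\phi$ can be solved in $\tilde O(m^5n^8\phi)$ expected operations, for standard noise distributions with $\phi\ge1$. We reduce this to $\tilde O(mn\phi)$ in the same model. Within this bound, our algorithm solves the game for every discount factor simultaneously and finds Blackwell-optimal and mean-payoff-optimal strategies. We also construct sparse games that need $\Omega(mn\phi)$ different strategy pairs to cover all discount factors. The algorithm is therefore optimal, up to logarithmic factors, for listing these pairs.

## 1. Introduction

### The model

A game is played on a directed graph $G$ with $n\ge2$ vertices and $m$ edges. Loops and parallel edges are allowed. Every vertex belongs to Max or Min and has an outgoing edge. A *profile* selects one outgoing edge at each vertex, so it is a pair of positional strategies. It is *optimal* if both strategies are optimal from every starting vertex.

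We use the smoothed model of [ACL]. The rewards are $r=r_0+\xi$, where $r_0\in[-1,1]^m$ is arbitrary. The coordinates $\xi_a$ are independent, have densities at most $\phi$, and satisfy $\Pr[|\xi_a|>t]\le e^{-\theta t}$. As in [ACL], we count arithmetic operations and comparisons. Put
$$\kappa=\phi\,(1+1/\theta),\qquad \lambda=\log_2(2m\kappa).$$
Letting $t\to0$ in $1-e^{-\theta t}\le 2\phi t$ shows that $\kappa\ge1/2$. For Gaussian, Laplace or uniform noise of standard deviation $\sigma\le1$, we have $\kappa=\Theta(\phi)=\Theta(1/\sigma)$.

### Previous results

**Smoothed bounds.** Loff and Skomra proved polynomial running time with high probability on ergodic graphs [LS24]. They later did so on arbitrary graphs, for both policy iteration and value iteration under Gaussian noise [LS26]. Their running times are governed by a condition number that measures the smallest gap in the instance.

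Asadi, Chatterjee and Luo [ACL] proved a bound in expectation. With $\kappa'=(\phi+1)(1+1/\theta)\ge\kappa$, their algorithm makes $\tilde O(m^3n^5\kappa')$ iterations in expectation, each costing $\tilde O(m^2n^3)$. Their bound for success probability $1-\varepsilon$ is $\tilde O(m^3n^2\kappa'/\varepsilon)$ iterations.

**Worst-case bounds.** OpenAI has since shown that mean-payoff games can be solved in strongly polynomial time [OAI]. See Fearnley [F] for $\ell_\infty$-contractions, and Lu, Xiao and Fang [LXF] for games with real data. Polynomiality alone therefore no longer requires noise, but the known degrees are large. Comin [C] proves $O(m+n^{175})$ for mean-payoff games with integer rewards, and derives $O(m+n^{58.70})$ from a search of Hajiaghayi and Mittal. The latter is the best explicit strongly polynomial bound I know of.

### New results

An *atlas* divides $[0,1)$ into intervals. Each interval carries a profile $\pi$ and at most one further edge $a$. For every discount factor in the interval, every optimal profile is either $\pi$ or $\pi$ with $a$ switched in. The next interval carries one of these two profiles, so only the first profile is stored in full. The last interval has no further edge. Its profile is thus *Blackwell-optimal*: optimal for all discount factors close to 1.

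**Theorem 1.** There is a deterministic algorithm, which is not given $\phi$ or $\theta$, that computes an atlas in $O(mn\kappa\lambda^5)$ expected operations. The atlas has $O(mn\kappa\lambda^2)$ intervals in expectation. In particular, exact values and optimal strategies can be computed in $O(mn\kappa\lambda^5)$ expected operations, both for the mean-payoff game and for any discount factor.

**Theorem 2.** Given $\kappa$ and $\varepsilon\in(0,1/2)$, a variant solves the mean-payoff game, or the game with any given discount factor, with probability at least $1-\varepsilon$ within
$$mn\kappa\cdot 2^{O(\sqrt{\log(m\kappa/\varepsilon)})}$$
operations.

**Theorem 3.** Let $N\ge16$ and $2^{-N/2}\le\nu\le 1/(10\log_2N)$. There is a game with $\Theta(N)$ vertices and edges, and no parallel edges, with the following property. Under uniform noise on $[-\nu,\nu]$, almost surely every set that contains an optimal profile for each discount factor has at least $N^2/(80\nu)=\Omega(mn\kappa)$ elements.

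| | Expected operations | With probability $1-\varepsilon$ |
|---|---|---|
| [ACL] | $\tilde O(m^5n^8\kappa')$ | $\tilde O(m^5n^5\kappa'/\varepsilon)$ |
| This paper | $\tilde O(mn\kappa)$ | $mn\kappa\,(m\kappa/\varepsilon)^{o(1)}$ |

For noise of constant size, Theorem 1 matches, up to logarithms, Karp's classical $O(mn)$ bound for the *one-player* mean-payoff problem [K]. On graphs without parallel edges, it is below the $n^{58.70}$ bound whenever $\kappa\le n^{55}$.

We do not improve the worst-case exponent. Also, Theorem 3 is a lower bound for listing the optimal profiles, and not for solving a single game.

### Method and credit

We raise the discount factor from 0 towards 1 and switch one edge at a time. On a short interval of discount factors, few unused edges can become optimal. We delete the other unused edges, contract the forced paths, and recurse on the two halves of the interval. The cost then depends on the *number* of nearly tight edges. The *smallest* gap affects only the precision.

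Increasing the discount factor is the approach of [LS24, ACL]. Lemma 6 extends their single-edge conditioning argument to sets of edges. Lemma 7 sharpens the reachability argument of [ACL]. Counting pivots on short parameter intervals goes back to Spielman and Teng [ST]. Recursive deletion and contraction is modelled on Eppstein's offline algorithm for dynamic minimum spanning trees [E].

## 2. Deterministic estimates

Let $M=\|r\|_\infty$. For a discount factor $\gamma$, write $\rho=1-\gamma$. If the play of a profile $\pi$ from $u$ has rewards $z_0,z_1,\dots$, its normalized payoff is
$$V^\pi_u(\gamma)=\rho\sum_{i\ge0}\gamma^iz_i .$$
The value $V_u(\gamma)$ is the max-min of these payoffs over positional strategies.

Put $s_u=1$ at Max vertices and $s_u=-1$ at Min vertices. The *slack* of an edge $a$ from $u$ to $w$ is
$$S^\pi_a(\gamma)=s_u\big(V^\pi_u(\gamma)-\rho\, r_a-\gamma V^\pi_w(\gamma)\big).$$
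Define $S_a(\gamma)$ in the same way, with $V$ in place of $V^\pi$. A *subgame* is a set of edges containing an outgoing edge of every vertex.

We use three standard facts [S, LL].

* **(F1)** The vector $V(\gamma)$ is the unique solution of the Bellman equations. These say that $S_a(\gamma)\ge0$ for all $a$, with equality for some edge leaving each vertex. A profile $\pi$ is optimal if and only if $S^\pi_a(\gamma)\ge0$ for all $a$, if and only if $S_a(\gamma)=0$ for all $a\in\pi$. In that case $V^\pi(\gamma)=V(\gamma)$.
* **(F2)** Consequently, a subgame containing a profile that is optimal at $\gamma$ has the same values at $\gamma$ as $G$. Its optimal profiles at $\gamma$ are optimal in $G$.
* **(F3)** A Blackwell-optimal profile exists, and every such profile is mean-payoff optimal.

Let $g^\pi_u$ be the mean reward of the cycle that $\pi$ reaches from $u$. For an edge $a$ from $u$ to $w$, put $D^\pi_a=s_u(g^\pi_u-g^\pi_w)$.

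**Lemma 4.**

(a) Each $S_a$ is $13nM$-Lipschitz on $[0,1)$.

(b) For every $\pi$ and $a$ there is a number $C^\pi_a$, with $|C^\pi_a|\le5nM$, such that for all $\gamma\in[0,1)$,
$$\left|\frac{S^\pi_a(\gamma)}{\rho}-\frac{D^\pi_a}{\rho}-C^\pi_a\right|\le 9n^2M\rho .$$

*Proof.* Consider a sequence $(z_i)$, bounded in absolute value by $B$, whose preperiod and period sum to at most $n$. Let $\bar z$ be its mean over a period. Full periods cancel in $Z_j=\sum_{i\le j}(z_i-\bar z)$, so $|Z_j|\le2nB$. Summation by parts gives
$$\sum_i\gamma^i(z_i-\bar z)=\rho\sum_j\gamma^jZ_j,\qquad\text{so}\qquad \Big|\sum_i\gamma^i(z_i-\bar z)\Big|\le 2nB. \tag{1}$$

Apply this to the rewards along the play of $\pi$ from $u$. We get
$$V^\pi_u=g^\pi_u+\rho^2\sum_j\gamma^jZ_j,\qquad |Z_j|\le2nM.$$
The derivative in $\gamma$ has absolute value at most
$$2nM\Big(2\rho\sum_j\gamma^j+\rho^2\sum_j j\gamma^{j-1}\Big)=6nM.$$
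Maxima and minima preserve Lipschitz constants, so $V_u$ is $6nM$-Lipschitz. Since $|V_w|\le M$, the slack $S_a$ has Lipschitz constant at most $12nM+2M\le13nM$. This proves (a).

For (b), write $V^\pi_u=g^\pi_u+\rho b_u$, where $b_u=\rho\sum_j\gamma^jZ_j$. The sequence $(Z_j)$ is again eventually periodic, with preperiod and period summing to at most $n$. Let $h_u$ be its mean over a period. Then $|b_u|,|h_u|\le2nM$, and (1) applied to $(Z_j)$ gives $|b_u-h_u|\le4n^2M\rho$. Substituting,
$$S^\pi_a/\rho=D^\pi_a/\rho+s_u(g^\pi_w-r_a+b_u-\gamma b_w).$$
Take $C^\pi_a=s_u(g^\pi_w-r_a+h_u-h_w)$. Then $|C^\pi_a|\le 2M+4nM\le5nM$. The error is at most $(8n^2+2n)M\rho\le9n^2M\rho$. ∎

Say that $\pi$ *passes the final test at* $\rho_0$ if every edge $a\notin\pi$ satisfies
$$D^\pi_a\ge0\qquad\text{and}\qquad S^\pi_a(1-\rho_0)>18n^2M\rho_0^2 .$$
Payoffs and cycle means of a profile are found by traversing its graph, so the test takes $O(m)$ operations.

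**Lemma 5.** A profile that passes the final test at $\rho_0$ is the unique optimal profile for every $\gamma\in[1-\rho_0,1)$.

*Proof.* Let $a\notin\pi$ and $\rho\le\rho_0$. Apply Lemma 4(b) at $\rho$ and at $\rho_0$, and use $D^\pi_a/\rho\ge D^\pi_a/\rho_0$. This gives
$$S^\pi_a(\gamma)/\rho\ \ge\ S^\pi_a(1-\rho_0)/\rho_0-18n^2M\rho_0>0 .$$
Now apply (F1). ∎

## 3. Probabilistic estimates

Let $K(\gamma,\delta)$ be the number of edges $a$ with $0<S_a(\gamma)\le\delta$.

**Lemma 6.** Fix $\gamma\in[0,1)$, $\delta>0$ and a set $A$ of $i$ edges. The probability that some optimal profile avoids $A$, while $S_a(\gamma)\le\delta$ for all $a\in A$, is at most $(\phi\delta/\rho)^i$. Consequently, the optimal profile at $\gamma$ is almost surely unique, and
$$\mathbb E\binom{K(\gamma,\delta)}{i}\le\frac{(m\phi\delta/\rho)^i}{i!}.$$

*Proof.* The event is empty unless deleting $A$ leaves a subgame. Condition on the rewards outside $A$, which determine the values of that subgame. On the event, these values equal $V(\gamma)$, by (F2). The inequalities $0\le S_a(\gamma)\le\delta$ therefore confine each $r_a$, for $a\in A$, to a fixed interval of length $\delta/\rho$. Independence gives the first claim.

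Taking $i=1$ and $\delta\to0$ gives uniqueness. Edges of positive slack lie outside every optimal profile, so summing over $A$ gives the last claim. ∎

Let $g_u$ denote the mean-payoff value of $u$.

**Lemma 7.** For every $B>0$,
$$\Pr[\,0<g_u-g_v\le B\text{ for some }u,v\,]\le mn\phi B.$$

*Proof.* For a positional strategy $\tau$ of Min, let $G_\tau$ be $G$ with Min's other edges deleted. Then $g_v$ is the minimum, over $\tau$, of the largest mean of a simple cycle reachable from $v$ in $G_\tau$.

For an edge $a$, let $\alpha_{a,v}$ be this minimum restricted to those $\tau$ for which no path from $v$ in $G_\tau$ uses $a$. Set $\alpha_{a,v}=\infty$ if there is no such $\tau$. This number does not depend on $r_a$.

Let $f_a(x)$ be the mean-payoff value at the tail of $a$ when $r_a$ is replaced by $x$. The function $f_a$ is continuous, nondecreasing and piecewise affine. Define
$$Y=\sum_{a,v}f_a'(r_a)\,\mathbf 1\big[\alpha_{a,v}<f_a(r_a)\le\alpha_{a,v}+B\big]\ \ge 0.$$
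Integrating over $r_a$ first shows that each term has expectation at most $\phi B$. Hence $\mathbb EY\le mn\phi B$. It remains to show that $Y\ge1$ almost surely on the event in the lemma.

Almost surely, distinct simple cycles have distinct means. Suppose $0<g_u-g_v\le B$. Take a mean-payoff-optimal profile, with Min strategy $\tau$, and let $\mathcal C$ be the cycle it reaches from $u$. This cycle has mean $g_u$, and each of its vertices has value $g_u$.

The cycle $\mathcal C$ lies in $G_\tau$. It is not reachable from $v$ there, because $\tau$ is optimal and $g_v<g_u$. Thus every $a\in\mathcal C$ has $\alpha_{a,v}=g_v$ and $f_a(r_a)=g_u$.

The continuous function $f_a$ always equals the mean of some simple cycle. These means are distinct at $r$, so $f_a$ equals the mean of $\mathcal C$ near $r_a$. Therefore $f_a'(r_a)=1/|\mathcal C|$. Summing over $a\in\mathcal C$ gives $Y\ge1$. ∎

**Lemma 8.** Let $W>0$ and $0<\rho_0\le1/n$. The probability that $M\le W$ and some Blackwell-optimal profile fails the final test at $\rho_0$ is at most $59\,mn^2\phi W\rho_0$.

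*Proof.* Suppose $M\le W$, and let $\pi$ be Blackwell-optimal. Then $g^\pi=g$, and $D^\pi_a=\lim_{\gamma\to1}S^\pi_a(\gamma)\ge0$ for all $a$. If the test fails at an edge $a\notin\pi$, Lemma 4(b) gives
$$D^\pi_a/\rho_0+C^\pi_a\le\delta:=27n^2W\rho_0 .$$

If $D^\pi_a>0$, then $D^\pi_a\le32nW\rho_0$. By Lemma 7, this happens for some $a$ with probability at most $32mn^2\phi W\rho_0$.

If $D^\pi_a=0$, then $S_a(\gamma)/\rho\to C^\pi_a\le\delta$ as $\gamma\to1$. Fix $\delta'>\delta$. For all large $i$, an optimal profile at $\gamma=1-2^{-i}$ avoids $a$, and $S_a(\gamma)\le\delta'2^{-i}$. For fixed $a$ and $i$, this event has probability at most $\phi\delta'$, by Lemma 6. Apply Fatou's lemma, let $\delta'\downarrow\delta$, and sum over $a$. This case contributes at most $m\phi\delta=27mn^2\phi W\rho_0$. ∎

Lemmas 5 and 8 also improve the tail bound of [ACL] for the Blackwell threshold by a factor of order $m$: take $\rho_0=1/x$ and $W=1+\ln(mx)/\theta$.

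## 4. The algorithm

An *attempt* has two integer parameters, a precision $p\ge\log_2m$ and a leaf size $b\ge1$. Theorem 1 uses $b=1$. An attempt either aborts or returns a correct answer.

The attempt processes the *phases*
$$P_k=[1-2^{-k},\,1-2^{-k-1}],\qquad k=0,\dots,p-1,$$
in order. An interval has *depth* $j$ if it is obtained from a phase by $j$ bisections.

### 4.1 Truncated series

In phase $k$, substitute $\gamma=1-2^{-k}(1-x)$, where $0\le x\le1/2$. We compute in the ring
$$\mathcal R=\mathbb R[x]/(x^{3p}).$$
Addition, multiplication and inversion of a unit each cost $O(p^2)$ operations. Let $\tilde S^\pi_a$ be the Taylor polynomial of $S^\pi_a$ at $x=0$ of degree less than $3p$.

**Lemma 9.** Throughout the phase, $|\tilde S^\pi_a-S^\pi_a|\le\eta:=10M2^{-3p}$.

*Proof.* Each $\gamma^i$ is a polynomial in $x$ with nonnegative coefficients, and $\sum_i\gamma^i=2^k/(1-x)$. So every coefficient of $\sum_i\gamma^iz_i$ has absolute value at most $2^kM$. Multiplying by $\rho=2^{-k}(1-x)$ shows that the coefficients of $V^\pi_u$ are bounded by $2M$.

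The two coefficients of $\gamma$ are nonnegative and sum to 1, so the coefficients of $S^\pi_a$ are bounded by $5M$. Summing the tail for $x\le1/2$ gives the claim. ∎

### 4.2 Compressed subgames

We store a subgame using a vertex set $U$ that includes every vertex with at least two outgoing edges in the subgame. Each subgame edge $a$, from $u\in U$ to $w$, has a *record* $(w_a,R_a,Q_a)$. Here $w_a\in U\cup\{\bot\}$ and $R_a,Q_a\in\mathcal R$. We require that, for every profile $\pi$ of the subgame,
$$\rho\, r_a+\gamma V^\pi_w=R_a+Q_aV^\pi_{w_a}\quad\text{in }\mathcal R,\qquad\text{where }V^\pi_\bot=0. \tag{2}$$
If $w_a\ne\bot$, we also require $Q_a=\gamma^\ell$ for some $\ell\ge1$.

The *size* is the number of records. Vertices outside $U$ are never accessed. The whole game has size $m$, with records $(w,\rho r_a,\gamma)$.

**Lemma 10.** For a compressed subgame of size $s$, each of the following takes $O((s+1)p^2)$ operations.

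(a) Given a profile $\pi$ of the subgame, compute $\tilde S^\pi_a$ for all recorded edges.

(b) Remove from $U$ all vertices with only one outgoing edge, preserving (2).

*Proof.* (a) The equations
$$V^\pi_u=R_{\pi(u)}+Q_{\pi(u)}V^\pi_{w_{\pi(u)}},\qquad u\in U,$$
give each vertex of $U$ one successor. Composing them around a cycle gives an equation $V^\pi_u=R+\gamma^\ell V^\pi_u$ with $\ell\geq1$. The element $1-\gamma^\ell$ has positive constant term, so it is a unit. Solve one such equation per cycle, then propagate backwards from the cycles and from $\bot$. The slacks now follow from (2).

This takes $O(s)$ ring operations. Truncation is a ring homomorphism, so the results are exactly the Taylor polynomials $\tilde S^\pi_a$.

(b) Perform the same traversal on the vertices to be removed, stopping at retained vertices. It expresses the payoff of each removed vertex as $R+QV^\pi_w$, where $w$ is a retained vertex or $\bot$. A vertex leading into a cycle of removed vertices gets $w=\bot$. Substitute these expressions into the retained records. ∎

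In particular, errors do not accumulate under repeated compression. The only error is the one in Lemma 9.

### 4.3 The sweep

The current profile $\pi$ is kept in one global array. Initially it selects the best immediate reward for the owner of each vertex, which is optimal at $\gamma=0$.

**Sweep$(I,\Gamma)$**, for an interval $I=[\gamma',\gamma'']$ and a compressed subgame $\Gamma$:

1. Make a copy of $\Gamma$. Delete from it each recorded edge $a\notin\pi$ with
$$\tilde S^\pi_a(\gamma')>13nM|I|+\eta .$$
Call the surviving edges outside $\pi$ *candidates*, and let $c(I)$ be their number. Apply Lemma 10(b) to obtain $\Gamma'$.
2. If $c(I)\le b$, then $I$ is a *leaf*. Search the profiles of $\Gamma'$ for a profile $\pi'$ with $\tilde S^{\pi'}_a(\gamma'')>\eta$ for all recorded edges $a\notin\pi'$. Abort if there is none. Otherwise output $I$, its candidates and the changes from $\pi$ to $\pi'$. Apply these changes to $\pi$ and return.
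3. Otherwise, abort if $I$ has depth $p$. If its depth is smaller, $I$ is *split*: call Sweep with $\Gamma'$ on the left half of $I$, and then on the right half.

The attempt calls Sweep$(P_k,G)$ for $k=0,\dots,p-1$. It then applies the final test to $\pi$ at $\rho_0=2^{-p}$, and aborts if the test fails. Otherwise it outputs the last interval $[1-2^{-p},1)$.

Every vertex retained in $\Gamma'$ has a candidate. Hence $\Gamma'$ has size at most $2c(I)$ and has at most $2^{c(I)}$ profiles.

**Lemma 11.** At the start of each call Sweep$(I,\Gamma)$:

* $\pi$ is optimal at $\gamma'$;
* $\Gamma$ contains every profile that is optimal somewhere in $I$.

The second property also holds for $\Gamma'$. If the call returns, $\pi$ is optimal at $\gamma''$.

*Proof.* We use induction along the execution. Both properties hold for the first call.

Suppose they hold at the start of a call. Then $S^\pi_a(\gamma')=S_a(\gamma')$. By Lemma 9, a deleted edge has $S_a(\gamma')>13nM|I|$. By Lemma 4(a), its slack is positive throughout $I$, so no optimal profile uses it there. This proves the claim for $\Gamma'$.

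At a leaf, Lemma 9 shows that the accepted profile has nonnegative slack at $\gamma''$ on every edge of $\Gamma'$. It is therefore optimal in $\Gamma'$, and so in $G$ by (F2).

At a split interval, the left call starts with both properties. It returns a profile optimal at the midpoint, so the right call starts with both properties too. The same reasoning applies between consecutive phases. ∎

By Lemmas 5 and 11, a successful attempt with $b=1$ outputs an atlas.

For any $b$, the output solves the game at any given $\gamma$. Replay the changes up to the interval containing $\gamma$. Then test its at most $2^b$ profiles exactly, using (F1), in $O(m)$ operations each. By (F3), the last profile solves the mean-payoff game, and its cycle means are the values.

## 5. Running time

By Lemma 6, we may assume that the optimal profile is unique at every dyadic discount factor.

### 5.1 One attempt

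Let
$$X=\sum_{I\text{ split}}c(I).$$
The $p$ calls on whole phases receive games of size $m$. The two children of a split interval $I$ receive games of size at most $2c(I)$. The number of leaves is at most $p$ plus the number of split intervals, which is at most $p+X$. By Lemma 10, the attempt costs
$$O\big(p^2\,[\,pm+b2^b(p+X)\,]\big). \tag{3}$$

For the analysis, set
$$W=1+\frac{p+\ln m}{\theta},\qquad \Lambda=26\,mn\phi W\le52\,mn\kappa p .$$
The tail assumption gives $\Pr[M>W]\le e^{-p}$.

For every interval $I=[\gamma',\gamma'']$ of depth $j\le p$, whether visited or not, define
$$K_I=K(\gamma',\,26nW|I|).$$
If $I\subseteq P_k$, then $|I|=2^{-k-1-j}$ and $1-\gamma'\ge2^{-k-1}$. Lemma 6 therefore gives
$$\mathbb E\binom{K_I}{i}\le\frac{\mu_j^i}{i!},\qquad\text{where }\mu_j=\Lambda2^{-j}. \tag{4}$$

A candidate of $I$ satisfies $0<S_a(\gamma')\le13nM|I|+2\eta$. Since $|I|\ge2^{-2p}$, we have $2\eta\le13nM|I|$. Hence
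$$M\le W\quad\Longrightarrow\quad c(I)\le K_I\ \text{ for every visited }I. \tag{5}$$

**Lemma 12.** An attempt aborts with probability $O\big((mn\kappa)^2p^32^{-p}\big)$.

*Proof.* Outside the event $M>W$, there are three ways to abort.

* *Step 3 aborts.* Then some interval of depth $p$ has $K_I\ge2$. By (4), this has probability at most $p2^p\mu_p^2=p\Lambda^22^{-p}$.
* *Step 2 aborts.* The optimal profile at $\gamma''$ lies in $\Gamma'$, and it is acceptable unless $K(\gamma'',2\eta)\ge1$. We have $2\eta\le20W2^{-3p}$. There are $p2^p$ possible right endpoints, each with $1-\gamma''\ge2^{-p}$. By Lemma 6, the total probability is at most $20pm\phi W2^{-p}$.
* *The final test fails.* If a Blackwell-optimal profile passes the test, it is the unique optimal profile at $1-2^{-p}$, so it equals $\pi$. By Lemma 8, this case has probability at most $59mn^2\phi W2^{-p}$.

Add these bounds and $e^{-p}$, using $\phi W\le2p\kappa$ and $m\kappa\ge1$. ∎

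**Lemma 13.** For $b=1$, an attempt has expected cost $O(mn\kappa p^5)$ and an expected $O(mn\kappa p^2)$ leaves.

*Proof.* There are always fewer than $p2^p$ split intervals, so $X\le pm2^p$. By (4) and (5),
$$\mathbb EX\le p\sum_{j<p}2^j\mu_j+pm2^pe^{-p}\le p^2\Lambda+pm .$$
The cost bound follows from (3).

A split interval has $c(I)\ge2$. So the expected number of split intervals is at most
$$p\sum_{j\ge0}2^j\min\{1,\mu_j^2/2\}+p2^pe^{-p}\le3p\Lambda+p .$$
This gives the bound on the leaves. ∎

### 5.2 Proof of Theorem 1

Take $b=1$. Start with $p=\lceil\log_2m\rceil$ and double $p$ after each abort. By Lemma 12, this terminates almost surely. By Section 4, the output is an atlas.

Let $C$ be a large absolute constant. By Lemma 13, the attempts with $p\le C\lambda$ have total expected cost $O(mn\kappa\lambda^5)$. They have $O(mn\kappa\lambda^2)$ leaves in total, in expectation.

An attempt with $p>C\lambda$ runs only if the attempt with precision $p/2$ aborted. Call this event $F$. Both attempts use the same rewards, so we cannot assume independence. Instead we split $X$ by depth. By (5), and since split intervals have $c(I)\ge2$,
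$$X\le pm2^{p/4+1}+pm2^p\,\mathbf 1[M>W]+\sum_{p/4<\operatorname{depth}(I)<p}K_I(K_I-1).$$
By (4), the last sum has expectation at most
$$p\sum_{j>p/4}2^j\mu_j^2\le2p\Lambda^22^{-p/4}.$$
The middle term has expectation at most $pm(2/e)^p\le pm2^{-p/4}$. Lemma 12 gives $\Pr[F]=O((mn\kappa)^2p^32^{-p/2})$.

Combining these bounds with (3), the expected cost of this attempt, counted only on $F$, is at most
$$(2m\kappa p)^{O(1)}\,2^{-p/4}.$$
For large $C$, these quantities sum to $O(1)$ over $p>C\lambda$. The number of leaves is at most the cost, so the same bound applies to the leaves. ∎

### 5.3 Proof of Theorem 2

Run one attempt with
$$p=\lceil C\log_2(m\kappa/\varepsilon)\rceil,\qquad b=\lceil\sqrt p\,\rceil .$$
If it aborts, run the algorithm of Theorem 1.

Put $j_*=\lceil\log_2\Lambda\rceil+2b$. For large $C$ we have $j_*\le p$. Since $\mu_{j_*}\le2^{-2b}$, (4) shows that the probability that some interval of depth $j_*$ has $K_I>b$ is at most
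$$p2^p\,2^{-2b(b+1)}\le p2^{-p}.$$

For an integer $i\ge6\mu_j$, (4) also gives $\Pr[K_I\ge i]\le(e\mu_j/i)^i\le2^{-i}$. There are fewer than $p2^{p+1}$ intervals. So, except with probability $2p2^{-p}$, every interval of every depth $j\le p$ has $K_I\le6\mu_j+2p$.

For large $C$, these two exceptional events, the event $M>W$, and the event of an abort have total probability at most $\varepsilon$. Outside them, no interval of depth $j_*$ is split, and
$$X\le p\sum_{j<j_*}2^j(6\mu_j+2p)=O(p^2\Lambda4^b).$$
By (3), the cost is $mn\kappa\,8^bp^{O(1)}=mn\kappa\,2^{O(\sqrt p)}$. This also covers extracting the solution for a given discount factor. ∎

## 6. The lower bound

We prove Theorem 3. The construction iterates the folding map $d\mapsto|d|-\beta$, which doubles the number of oscillations of a function. Exponentially many breakpoints in a single reward parameter were already known for unperturbed games; see [LS24]. Here we count the oscillations in $\gamma$ that survive the noise.

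In this section, $v=V/(1-\gamma)$ denotes the unnormalized value. All stated rewards are those of $r_0$, and the actual rewards differ from them by at most $\nu$. Vertices with one outgoing edge may belong to either player. Uniform noise on $[-\nu,\nu]$ has $\phi=1/(2\nu)$ and $\theta=1/\nu$, so $\kappa=\Theta(1/\nu)$.

**Parameters.** Let $T=\lfloor\log_2(N/(40\nu))\rfloor$. The assumptions give $1\le T\le N$ and
$$T\nu\le\nu\log_2N+\nu\log_2\frac1{40\nu}\le\frac1{10}+\frac1{40}=\frac18 .$$
Define
$$\delta_i=\frac{N2^{-i}+4}{24N}+2\nu,\qquad A_0=N,\qquad A_{i+1}=\frac{(1-\delta_i)A_i}{2}-8\nu .$$
Then $\sum_{i<T}\delta_i\le1/2$, so $\prod_{i<T}(1-\delta_i)\ge1/2$. For $0\le i\le T$, it follows that
$$4\nu\le N2^{-i-1}-16\nu\le A_i\le N2^{-i}.$$

**The game.** It has three parts.

* *Base.* The vertex $y_0$ has a loop of reward 0. From $x_0$, a forced path of $24N$ edges of reward $-1$ leads to a loop of reward 1.
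* *Fold $i$, for $0\le i<T$.* Let $\beta_i=A_i/2$ and $\ell_i=\lceil\beta_i\rceil$. Create a Max vertex $u_i$ and a Min vertex $w_i$, each with edges of reward 0 to $x_i$ and $y_i$. From a new vertex $x_{i+1}$, a forced path of $\ell_i$ edges of reward $-\beta_i/\ell_i$ leads to $u_i$. From a new vertex $y_{i+1}$, a forced path of $\ell_i$ edges of reward 0 leads to $w_i$.
* *Observers.* There are $N$ further Max vertices, each with edges of reward 0 to $x_T$ and $y_T$.

Since $\sum_i\ell_i\le N+T$, the game has $\Theta(N)$ vertices and edges.

Let $d_i(\gamma)=v(x_i)-v(y_i)$, which is continuous in $\gamma$. Put $\gamma_0=1-1/(24N)$. Call a compact interval in $[\gamma_0,1)$ *$i$-good* if $d_i$ takes both values $A_i$ and $-A_i$ on it.

**A 0-good interval exists.** The number $(1-\gamma)d_0(\gamma)$ is within $2\nu\le1/5$ of $2\gamma^{24N}-1$. Therefore
$$d_0(\gamma_0)\le24N(2/e-4/5)<-N,$$
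while $d_0(\gamma)\to+\infty$ as $\gamma\to1$.

**Each fold doubles the number of good intervals.** Write $\beta=\beta_i$ and $\ell=\ell_i$. The Bellman equations give
$$\Big|\,d_{i+1}-\gamma^{\ell+1}|d_i|+\frac\beta\ell\sum_{s<\ell}\gamma^s\Big|\le2(\ell+1)\nu\le2\beta\nu+4\nu. \tag{6}$$
For $\gamma\ge\gamma_0$, we have $\gamma^{\ell+1}\ge1-(\beta+2)/(24N)$. Since $2\beta\le N2^{-i}$, (6) implies
$$|d_i|=4\nu\ \Longrightarrow\ d_{i+1}\le-\beta(1-\delta_i)+8\nu=-A_{i+1},$$
$$|d_i|=A_i\ \Longrightarrow\ d_{i+1}\ge\beta(1-\delta_i)-4\nu\ge A_{i+1}.$$

By continuity, an $i$-good interval contains a subinterval $J^+$ on which $d_i\ge4\nu$ and on which $d_i$ takes both values $4\nu$ and $A_i$. It also contains a subinterval $J^-$ with the same properties for $-d_i$. By the two implications, both subintervals are $(i+1)$-good.

The two rewards at $u_i$ differ by at most $2\nu<4\gamma\nu$. So every optimal profile moves from $u_i$ to $x_i$ on $J^+$, and to $y_i$ on $J^-$. By induction, there are $2^T$ intervals that are $T$-good and that force pairwise different choices at $(u_0,\dots,u_{T-1})$.

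**The observers multiply the count.** An observer must move to $x_T$ when $\gamma d_T(\gamma)$ exceeds a threshold, and to $y_T$ when it is below that threshold. The threshold is the difference of the observer's two rewards, so it lies in $[-2\nu,2\nu]$. Almost surely, the $N$ thresholds are distinct.

On a $T$-good interval, $\gamma d_T(\gamma)$ takes values below $-2\nu$ and above $2\nu$. It therefore forces $N+1$ different patterns of observer choices. In total, at least
$$(N+1)2^T\ge N^2/(80\nu)$$
profiles are needed. ∎

## References

[ACL] A. Asadi, K. Chatterjee, R. Luo. *Algorithms with smoothed polynomial-time complexity for deterministic discounted-sum and mean-payoff games.* arXiv:2610.14150, 2026.

[C] C. Comin. *Explicit strongly polynomial bounds for mean-payoff and parity games.* arXiv:2612.09645, 2026. Theorem 2 and Corollary 3. The work of Hajiaghayi and Mittal is cited as reported there.

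[E] D. Eppstein. *Offline algorithms for dynamic minimum spanning tree problems.* J. Algorithms 17, 1994.

[F] J. Fearnley. *How OpenAI solved the $L_\infty$-norm contraction problem in polynomial time.* arXiv:2612.02217, 2026.

[K] R. M. Karp. *A characterization of the minimum cycle mean in a digraph.* Discrete Math. 23, 1978.

[LL] T. M. Liggett, S. A. Lippman. *Stochastic games with perfect information and time average payoff.* SIAM Review 11, 1969.

[LS24] B. Loff, M. Skomra. *Smoothed analysis of deterministic discounted and mean-payoff games.* ICALP 2024; arXiv:2402.03975.

[LS26] B. Loff, M. Skomra. *Smoothed analysis of policy iteration and value iteration for deterministic discounted and mean-payoff games played on any graph.* arXiv:2610.22149, 2026.

[LXF] T. Lu, H. Xiao, Q. Fang. *A polynomial algorithm for stochastic mean-payoff games with a fixed number of random positions.* arXiv:2611.35463, 2026.

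[OAI] OpenAI. *Strongly polynomial linear programming.* Preprint, 2026. Theorem 11, as reported in [C].

[S] L. S. Shapley. *Stochastic games.* Proc. Natl. Acad. Sci. USA 39, 1953.

[ST] D. A. Spielman, S.-H. Teng. *Smoothed analysis of algorithms: why the simplex algorithm usually takes polynomial time.* J. ACM 51, 2004.
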